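# Severi varieties of K3 surfaces in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, on a general primitively polarised K3 surface of genus $g$ in characteristic $p>0$, the curves of given positive geometric genus in the primitive linear system form an irreducible family of the expected dimension, whose general member is nodal. If $p=2$ or $p^2\mid g-1$, "general" refers to one component of the moduli space. It follows that the Bryan–Leung numbers count these curves in every characteristic.

## Introduction

Let $X$ be a K3 surface over an algebraically closed field $k$, and let $L$ be a primitive ample line bundle with $L^2=2g-2$. The linear system $|L|$ has dimension $g$ and consists of curves of arithmetic genus $g$. For $0\le h\le g$, the *Severi variety*
$$V_h\subset |L|$$
is the locally closed set of integral curves whose normalisation has genus $h$. No condition is imposed on their singularities. Let $\mathcal F_g$ be the moduli stack of the pairs $(X,L)$ over $k$. Our main result is the following.

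**Theorem 1.** *Let $\operatorname{char}k=p>0$ and $g\ge2$. For all $(X,L)$ in a non-empty open subset of $\mathcal F_g$, the members of $|L|$ are integral, $V_0$ is finite, and for $1\le h\le g$ the variety $V_h$ is irreducible of dimension $h$, with nodal general member.*

If $p$ is odd and $p^2\nmid g-1$, then $\mathcal F_g$ is irreducible [MP], so this open set is dense. In the remaining cases we make no claim about other components that $\mathcal F_g$ might have. The proof also works in characteristic zero.

For complex plane curves, nodality is due to Zariski [Z] and irreducibility to Harris [H]. Christ, He and Tyomkin [CHT] extended both to all characteristics. This is not a formality: Tyomkin [T] showed that nodality fails on some toric surfaces in characteristic $p$.

For general complex K3 surfaces, nodality was proved by Chen [C2]. Ciliberto and Dedieu [CD] proved irreducibility of the universal Severi varieties for small $g$. Bruno and Lelli-Chiesa [BLC] proved that the closure of $V_h$ is connected for $h\ge1$ and irreducible for $h\ge4$. We know of no earlier counterpart of Theorem 1 in positive characteristic.

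Theorem 1 has an enumerative consequence. Define integers $N_{g,h}$ by
$$\sum_g N_{g,h}\,q^{g}=\Big(\sum_{n\ge1}n\,\sigma_1(n)\,q^n\Big)^h\prod_{n\ge1}(1-q^n)^{-24}.$$
Bryan and Leung [BL] showed that $N_{g,h}$ is the reduced Gromov–Witten invariant of a complex K3 surface which counts genus $h$ curves through $h$ points in a primitive class of square $2g-2$.

**Theorem 2.** *Let $(X,L)$ be as in Theorem 1 and $1\le h\le g$. Exactly $N_{g,h}$ distinct members of $V_h$ pass through $h$ general points of $X$.*

Here is an outline of the proof of Theorem 1. We degenerate $X$ to two ruled surfaces glued along an elliptic curve. A limit curve consists of one section of a ruling and chains of fibres. Such degenerations and chains appear in [CLM] and [C1]. Our model, with all reducible fibres on one side, resembles the stable Sen limit of [CDW].

The limit of a component of $V_h$ is a union of families indexed by combinatorial types. Many of them involve multiple covers, possibly wild or inseparable, and we never try to smooth these. Instead we show that the presence of one type forces the presence of another: otherwise a certain function on a normal surface would have an isolated zero or pole. This step plays the role of the tropical wall-crossing in [CHT]. It leads every component to the same family of nodal curves, along which the Severi variety is smooth.

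**Conventions.** Curves and their components are considered over geometric points. Discrete valuation rings are taken complete, with algebraically closed residue field, and are extended as needed for stable reduction.

**Preliminaries.** Let $\mathcal D$ be a nodal curve over a discrete valuation ring, with smooth generic fibre. We use the following standard description [BoL]. The points specialising to a smooth point, or to a node, form an open disc, or an annulus. A coordinate on it is given by a local parameter $\zeta$, or by $\zeta=\xi$ if the node has equation $\xi\eta=c$. In a nodal model dominating $\mathcal D$, each component over this point corresponds to a closed disc $|\zeta-a|\le|\rho|$, and $(\zeta-a)/\rho$ restricts to an affine coordinate on that component.

Along a branch $\beta$ of the special fibre, a non-zero section $\phi$ of a line bundle has a leading term, obtained by dividing by a power of the uniformiser and restricting. We write $\operatorname{ord}_\beta\phi$ for its order at the origin of $\beta$.

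**Lemma.** *Let $Z$ be a point or a connected union of components of the special fibre. Let $\phi$ be a non-zero section of a line bundle $N$ on the formal neighbourhood of $Z$. The number of zeros of $\phi$ on the generic fibre which specialise into $Z$ is*
$$\deg N|_Z+\sum_{\beta\text{ leaving }Z}\operatorname{ord}_\beta\phi .$$

**Proof.** For a point this is Weierstrass preparation on a disc or an annulus. In general, sum over the points of $Z$. ◇

## A. The degeneration.

Fix an elliptic curve $E$ over $k$. Let $s,x_1',\dots,x_{16}'$ be the coordinates on $E^{17}$, and put $x_i=2x_i'$. Let $A$ be the semilocal ring of $E^{17}$ at the generic points of the divisors
$$x_i'=Ns,\qquad 1\le i\le16,\quad |N|\le g .$$
At the generic point of $\operatorname{Spec}A$, the points $s,x_1,\dots,x_{16}$ are linearly independent over $\mathbf Z$ modulo $E(k)$. At a closed point, one $x_i$ equals $2Ns$, and the other sixteen points remain independent.

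We work over $A$. A pencil of degree two on $E$ is determined by the sum, in the group law, of any of its divisors. Two distinct pencils embed $E$ in $\mathbf P^1\times\mathbf P^1$ as an anticanonical curve.

Let $R_1$ be the quadric given by the pencils with sums $0$ and $2gs$. Let $R_2$ be obtained from the quadric given by the sums $2s$ and $(6-2g)s+\sum x_i'$ by blowing up the points $s+x_i$. Write $\pi_j:R_j\to\mathbf P^1$ for the first projections. Their fibres meet $E$ in the divisors
$$[z]+[-z]\quad\text{for }\pi_1,\qquad [z]+[2s-z]\quad\text{for }\pi_2 .$$
The map $\pi_2$ has sixteen reducible fibres $e_i^+\cup e_i^-$, where $e_i^\pm$ meets $E$ at $s\pm x_i$.

Put $X_0=R_1\cup_E R_2$. The two normal bundles of $E$ have degrees $\pm8$ and sums $\pm4gs$, so they are dual. On each fibre, $X_0$ has trivial dualising sheaf and $H^1(\mathcal O)=0$.

On $R_1$ take the class of $g-1$ fibres of $\pi_1$ plus one fibre of the other ruling. On $R_2$ take $g$ fibres of $\pi_2$. Both have degree $2g$ and sum $2gs$ on $E$, so they glue to a line bundle $L$ with $L^2=2g-2$.

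Let $B=\operatorname{Spec}A[[t]]$. This is a regular excellent scheme of dimension two. We write $K$ for its function field.

**Proposition A.1.** *The pair $(X_0,L)$ extends to a flat projective family $(\mathcal X,L)$ over $B$. Locally along $E$ it is smooth over $\{uv=t\}$, with $R_1=\{u=0\}$ and $R_2=\{v=0\}$. The generic fibre $X_K$ is a K3 surface on which $L$ is ample.*

**Proof.** We use logarithmic deformations, as in [KN] and [N]. The bundles $\mathcal O_{R_1}(-E)$ and $\mathcal O_{R_2}(E)$ glue to a line bundle $M$. The evident sections $u$ of $M$ and $v$ of $M^{-1}$ make $X_0$ log smooth over the standard log point over $A$. Let $\Omega$ be the log cotangent bundle and $T$ its dual. By [K, 3.14], lifting from one order in $t$ to the next is obstructed in $H^2(T)$, and the liftings form a torsor under $H^1(T)$.

We compute on fibres over $\operatorname{Spec}A$. The restriction of $\Omega$ to $R_j$ is $\Omega^1_{R_j}(\log E)$. Since $E\cdot e_1^+=1$, the class $c_1(E)\in H^1(\Omega^1_{R_2})$ is non-zero. The residue sequence then shows that every global section of $\Omega$ vanishes on $R_2$. On $R_1$ it is therefore a regular form, and vanishes too. Serre duality gives $H^2(T)=0$.

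Next we show that $c_1(L)\ne0$ in $H^1(\Omega)$. Otherwise $c_1(L)$ would be a multiple of $c_1(E)$ in $H^1(\Omega^1_{R_j})$ for both $j$. On $R_2$, restriction to $e_1^+$ and to a section of $\pi_2$ gives $g=0$ in $k$. On $R_1$, the vector $(1,-1)\in k^2$ would then be a multiple of $(2,2)$, which is false in every characteristic.

By duality, cup product with $c_1(L)$ maps $H^1(T)$ onto $H^2(\mathcal O)$. This also holds over $A$, because $H^2(T)=0$. Hence at each order we can choose the lifting so that $L$ extends. The bundle $M$ and the sections $u,v$ extend with the log structure. Since $L^{m}\otimes M$ is ample on $X_0$ for $m\gg0$, the formal family is algebraic.

The local equation shows that $X_K$ is smooth. It has trivial canonical bundle and $H^1(\mathcal O)=0$, and $M$ is trivial on it. ◇

A *line* will mean an irreducible component of a fibre of $\pi_1$ or $\pi_2$.

**Lemma A.2.** *The systems $|L|$ form a $\mathbf P^g$-bundle $P\to B$. A member $C$ over $t=0$ is determined by $C\cap R_2$, which is an arbitrary sum of $g$ fibres of $\pi_2$. The part $C\cap R_1$ is a section $\Gamma$ of $\pi_1$ plus lines.*

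**Proof.** Restriction from $H^0(R_j,L)$ to $H^0(E,L)$ is injective, because $L(-E)$ has negative degree on the fibres of $\pi_j$. For $j=1$ both spaces have dimension $2g$. So $H^0(X_0,L)=H^0(R_2,L)$, and the higher cohomology vanishes by Mayer–Vietoris. The assertions follow. ◇

We call $\Gamma$ the *spine* of $C$, identify it with $\mathbf P^1$ by $\pi_1$, and put
$$Y=Y(C)=\Gamma\cap E .$$
This divisor contains no fibre $[z]+[-z]$ of $\pi_1$. If $C$ specialises to $C_0$, the limit of $Y(C)$ is $Y(C_0)$ plus such fibres, and the corresponding lines split off the spine. In particular, for each $z$ the difference of the multiplicities of that limit at $z$ and at $-z$ depends only on $C_0$. We call it the *net multiplicity* at $z$.

## B. Limits of curves.

The involutions $z\mapsto-z$ and $z\mapsto2s-z$ generate an infinite dihedral group. The lines meeting a given orbit form an infinite chain, and different chains are disjoint. Call an orbit *free* if it contains no point $s\pm x_i$ and no point of $E[2]+\mathbf Zs$. Its chain is infinite in both directions, and its lines meet $E$ transversally.

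Over the generic point of $\operatorname{Spec}A$ the other chains are as follows.

* The chain through $s+x_i$ consists of two halves, which begin with $e_i^+$ and $e_i^-$. Their successive lines in $R_2$ end at the points $\pm x_i+as$, for $a=1,3,5,\dots$.
* For $\epsilon\in E[2]$, the chains through $\epsilon+s$ and through $\epsilon$ begin with a line tangent to $E$. Their successive lines in $R_2$ end at the points $\epsilon+js$, with $j\ge1$ odd and even respectively.

Let $R$ be a discrete valuation ring with a map $\operatorname{Spec}R\to P$, sending the generic point over $K$ and the closed point over $t=0$. Let $f:\mathcal D\to\mathcal X_R$ be the stable limit of the normalisation of a component of the generic curve.

**Lemma B.1.** *Let $z\in E$, and let $Z$ be a connected component of $f^{-1}(z)$. The branches leaving $Z$ into $R_1$ and those leaving $Z$ into $R_2$ have the same total contact order with $E$.*

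**Proof.** Apply the preliminary Lemma to $f^*u$, which has no zeros on the generic fibre. Up to constants, its leading term is $u$ on a branch in $R_2$ and $1/v$ on a branch in $R_1$. ◇

**Corollary B.2.** *All members of $|L|$ on $X_{\bar K}$ are integral. In particular $L$ is primitive.*

**Proof.** Specialise a non-integral member along the $t$-adic valuation. The spine has multiplicity one, so some component specialises to a sum of lines. By B.1 its parts in $R_1$ and $R_2$ cut out the same divisor on $E$, of some degree $d>0$. The first has sum $0$ and the second has sum $ds+\sum c_ix_i$, with $c_i\in\mathbf Z$. This contradicts independence. ◇

Now let the generic curve have geometric genus $h$, and let $C$ be its limit. One component of $\mathcal D_0$ maps isomorphically to the spine, and we also call it $\Gamma$. The connected components of $\overline{\mathcal D_0\setminus\Gamma}$ are the *pieces*. We have
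$$h=\sum_Q\big(p_a(Q)+\#(Q\cap\Gamma)-1\big),\tag{1}$$
summed over the pieces $Q$. A piece contributing $0$ is a *tail*.

By B.1, a piece is attached at each point of $Y$. If $Q_j$ denotes the part of $f_*Q$ in $R_j$, then
$$Q_2\cap E-Q_1\cap E=\text{the part of }Y\text{ supported on }Q\cap\Gamma.\tag{2}$$
The image of a non-contracted piece is a finite segment of a chain. By (2), the piece is attached to $\Gamma$ at each point of $E$ where this segment stops, and the last line there lies in $R_2$. In a free orbit there are two such points. Thus, by (1),
$$C\text{ meets at most }h\text{ free orbits.}\tag{3}$$

**Lemma B.3.** *Suppose that $C$ lies over the generic point of $\operatorname{Spec}A$. A tail is attached either at a point $\epsilon+js$ with $j\ge1$, where $Y$ has even multiplicity, or at a point $\pm x_i+as$ with $a\ge1$ odd, where $Y$ has multiplicity one. Its image is the initial segment of the chain, or half-chain, ending at that point.*

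**Proof.** By stability a tail $Q$ is not contracted. Its image stops at only one point $z\in E$, so it is one of the stated initial segments. In the first case every line has degree two on $E$, and (2) gives the parity.

In the second case let $w$ be the multiplicity of $Y$ at $z$. By (2), $Q$ has degree $w$ over each line of its image. Let $G$ be the union of this image and the line of $R_1$ through $z$, with the point $-z$ removed. It is a Cartier divisor on $X_0\setminus\{-z\}$. Its normal bundle has degree $-1$ on $e_i^\pm$ and degree $0$ on the other complete components, and the last component is affine. So the normal bundle has no $H^1$, and $G$ extends to a formal relative divisor $\mathcal G$ over $R$.

Pull back the canonical section of $\mathcal O(\mathcal G)$ to the formal neighbourhood of $Q$. The bundle has degree $-w$ on $Q$. The section vanishes to order one on $\Gamma$ at $z$, since $\Gamma$ is a section of $\pi_1$. The preliminary Lemma gives $1-w\ge0$. ◇

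## C. The types of a component.

Until the end of Proposition F.2, $V_h$ is the Severi variety of $X_K$, and closures are taken in $P$.

**Lemma C.1.** *On any polarised K3 surface, every component of the Severi variety of genus $h$ has dimension at least $h$.*

**Proof.** This argument is well known; compare [BHT]. Deform the normalisation map together with the surface, over the $20$-dimensional versal base. By Riemann–Roch the deformation space has dimension at least $20+(h-1)$. It maps to the locus where $L$ extends, which has dimension $19$ by [D]. So its closed fibre has dimension at least $h$. ◇

**Proposition C.2.** *Let $V$ be an irreducible component of $V_h$ over $K$. Then $\dim V=h$, and every component of $\overline V\cap\{t=0\}$ dominates $\operatorname{Spec}A$. The generic curve of such a component has*
$$Y=\sum_{z\in F}[z]+\sum_{\epsilon\in E[2],\ j\ge1}2n_{\epsilon,j}\,[\epsilon+js]+\sum_{l=1}^hw_l\big([m_ls+\theta_l]+[m_ls-\theta_l]\big).\tag{4}$$
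*Here $F$ is a finite set of points $\pm x_i+as$ with $a\ge1$ odd, $n_{\epsilon,j}\ge0$, $w_l,m_l\ge1$, and the $\theta_l$ are algebraically independent over $A$.*

*The stable limit has tails at the points of the first two sums. For each $l$ it has one further piece, joining the points $m_ls\pm\theta_l$. This is a chain of $2m_l-1$ rational curves, each covering a line with degree $w_l$, with only one point over each of the two points of that line on $E$.*

**Proof.** Every point of $\overline V$ over $t=0$ is a limit as in Section B. By (3) and A.2, its residue field has transcendence degree at most $h$ over that of its image in $B$. So these fibres of $\overline V$ have dimension at most $h$. With C.1 this gives $\dim V=h$. It also shows that the fibres over closed points have codimension two in $\overline V$.

The generic curve of a component of $\overline V\cap\{t=0\}$ therefore lies over the generic point of $\operatorname{Spec}A$ and meets exactly $h$ free orbits, which are algebraically independent. By (1), each of them carries one piece, a tree of rational curves attached at two points, and all other pieces are tails. Now (2) and B.3 give (4), where $m_l$ is the number of lines of $R_2$ in the $l$-th segment.

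Finally, take a non-contracted component in a free orbit, and a point on it over each end of its line. By B.1 we can continue from these two points, line by line, until we reach $\Gamma$. A tree has only one path between its two points of attachment. So the component and the two points are unique. Stability excludes contracted components. ◇

We call the data $\tau=(F,n,(w_l,m_l))$ a *type of $V$*. The $l$-th piece is a *bridge*, of *weight* $w_l$ and *length* $m_l$, and its *ends* are $m_ls\pm\theta_l$. Every $V$ has at least one type, because $\overline V$ is proper over $B$.

The sum of $Y$ is $2gs$. So if $F=\emptyset$ and $n=0$, then $\sum w_lm_l=g$.

## D. Walls.

Assume $h\ge1$, and let $\tau$ be a type of $V$. Varying the $\theta_l$ gives a finite morphism $\operatorname{Spec}A\times E^h\to\overline V$. A *wall* is a prime divisor of the source at whose generic point the $2h$ ends have distinct images under $\pi_1$. This generic point gives a curve $C_0$, with spine $\Gamma_0$.

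Lift the specialisation from type $\tau$ to $C_0$ to the normalisation of $\overline V$. Let $W$ be the spectrum of the strict henselisation at the resulting point. It is normal and local, of dimension two. Whenever convenient, we replace $W$ by its normalisation in a finite extension of its function field. In particular, we assume that the generic curve has a smooth normalisation $\widetilde C$.

From now on, a *branch of $W$* is a component of $\{t=0\}\subset W$. Each branch has a type of $V$, and the points of its divisor $Y$ have limits at the closed point. By construction there is an *initial* branch, of type $\tau$, whose limits are given by the wall. A branch is *similar* to the initial one if it has the same type and corresponding points of $Y$ have the same limits.

Choose three sections of the family of curves over $W$ through general points of $\Gamma_0$. They give three points of $\widetilde C$.

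A *mark* on a line $\ell_0\subset C_0$ is a point of $\widetilde C$ whose image extends to a section over $W$ through a general point of $\ell_0$. Marks exist after a finite extension, because a local divisor transverse to $\ell_0$ cuts the family in a scheme finite and flat over $W$. By the same construction, a mark can be made to specialise to any given component of the stable limit on the initial branch whose image has $\ell_0$ in its limit.

**Proposition D.1.** *The three-pointed curve $\widetilde C$ extends to a stable curve $\mathcal S\to W$. The closed fibre is $\Gamma_0$ with $h$ pairs of points glued, namely the images under $\pi_1$ of the limits of the ends. Every mark extends to a section of $\mathcal S$.*

**Proof.** The stack $\overline{\mathcal M}_{h,3}$ has a finite cover by a scheme $Z$ [EHKV, Theorem 2.7]. We may assume that $\widetilde C$ defines a rational map $W\dashrightarrow Z$. Let $W'$ be the closure of its graph. The closed fibre $\Phi$ of $W'\to W$ is connected, since $W$ is normal.

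Every point of $\Phi$ is the centre of a discrete valuation, so its stable curve is the stabilisation of a stable limit with image $C_0$. If this curve is irreducible, it is $\Gamma_0$ with pairs of points glued, and these points lie in the finite set where $\Gamma_0$ meets the lines of $C_0$. Thus the irreducible curves form an open subset of $\Phi$ consisting of finitely many closed points.

This subset is not empty: by the definition of a wall, it contains the limit along the initial branch. Hence $\Phi$ is a point, and $W'=W$ by Zariski's main theorem.

Along every valuation centred at the closed point, a mark specialises to the image of the same finite set. The same theorem shows that it extends. ◇

This restricts the other branches in two ways. First, their bridges can be numbered so that the limits of the ends agree, up to sign, with those on the initial branch. Second, all net multiplicities agree.

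The two ends of a bridge add up to a positive multiple of $2s$. So if their limits do not lie in $E[2]+\mathbf Zs$, no sign can change, and the length is the same. If moreover the limits lie in a free orbit containing no other ends, the weight is the same too.

**Lemma D.2.** *Let the wall be given by putting $\theta_1$ equal to a point defined over $A$. Assume that $Y(C_0)$ has a point outside the free orbits whose multiplicity is impossible for a tail, according to B.3. Assume also that one of the following holds on the initial branch.*

(a) *A line splits off the spine over the limit of an end of the first bridge, and it is not the limit of any line of the curve.*

(b) *One line of the first bridge tends to $e_1^+\cup e_1^-$, and no other line tends into this fibre.*

*Then some branch is not similar to the initial one.*

**Proof.** Let $\xi\eta=c$ be a local equation of $\mathcal S$ at the node given by the first bridge.

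A point of $W$ with $t\ne0$ lies over $K$, so its curve is integral. This curve specialises to $C_0$. In (1), the $h-1$ remaining free orbits contribute at least $h-1$, and by assumption there is another piece which is not a tail. So the curve has geometric genus $h$, and $\mathcal S$ is smooth over that point. Hence $c$ vanishes only on branches. The same holds for $\xi(\sigma)$, for every section $\sigma$ through the node, because $\xi(\sigma)\eta(\sigma)=c$.

Suppose that all branches are similar to the initial one.

In case (a), let $\xi$ be the coordinate on the side of the node given by that end, and let $\sigma$ be a mark on the line which splits off. On every branch, $\sigma$ lies on the spine and off $E$, and it tends to the node from the side of $\xi$. So $\xi(\sigma)$ vanishes at the closed point of $W$, but on no divisor. This contradicts the principal ideal theorem.

In case (b), take marks $\sigma^\pm$ on $e_1^\pm$. On every branch they lie on the same component of the bridge, away from its nodes. So $r=\xi(\sigma^+)/\xi(\sigma^-)$ has neither zeros nor poles in codimension one, and is a unit on $W$.

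On the initial branch, C.2 gives
$$r^{w_1}=\lambda(\sigma^+)/\lambda(\sigma^-),$$
where $\lambda$ is a coordinate on the line having its zero and its pole on $E$. When the line breaks, the zero and the pole go to different components, and so do the marks. The right hand side therefore tends to $0$ or $\infty$, a contradiction. ◇

For the next lemma, let $\ell_0\subset C_0$ be a line of $R_2$ through $s$. Consider the following property of a branch.

**(T)** *Among the pieces attached at points tending to $\pm s$, exactly one component has $\ell_0$ in the limit of its image. This component maps isomorphically to a line $\ell$ with limit $\ell_0$. It meets the spine at a point $y\in E$ tending to $s$, at which both curves are transverse to $E$.*

**Lemma D.3.** *Assume that the initial branch has property* (T), *that no point of its divisor $Y$ tends to $-s$, and that $\ell_0$ or $\Gamma_0$ is tangent to $E$ at $s$. Then some branch does not have property* (T).

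**Proof.** Suppose that all branches have it. Choose marks $\sigma,\sigma'$ at distinct points of $\ell_0$, which on the initial branch lie on the component $\ell$. As sections of $\mathcal S$, they pass through the point $\pi_1(s)$ of the closed fibre. On any other branch they must therefore lie on a piece attached at a point tending to $\pm s$. By (T) they lie on $\ell$.

Let $\zeta$ be a relative coordinate of $\mathcal S$ at this point. If the point is a node, take $\zeta=\xi$, the coordinate on the side of $s$. We compute $\zeta(\sigma')-\zeta(\sigma)$ along a branch.

By transversality, the stable limit has equation $uv=t$ at the node $y$. The function $\zeta-\zeta(\sigma)$ has no zero on the generic fibre specialising to this node, and it vanishes simply on the spine. So near the node it is $v$ times a unit with value $d\zeta/dv$. As recalled in the Preliminaries, $(\zeta-\zeta(\sigma))/t$ is then an affine coordinate on $\ell\setminus\{y\}$. Its polar part at $y$ is $(d\zeta/dv)/u$.

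Let $\lambda$ be a coordinate on $\ell\cong\mathbf P^1$ vanishing at $y$. We find that
$$\kappa=\frac{\zeta(\sigma')-\zeta(\sigma)}{t}$$
is regular at the generic point of the branch, with value
$$\Big(\frac{dv|_\Gamma}{d\zeta}(y)\cdot\frac{du|_\ell}{d\lambda}(y)\Big)^{-1}\Big(\frac1{\lambda(\sigma')}-\frac1{\lambda(\sigma)}\Big).\tag{5}$$
This holds on all branches, so $\kappa$ is regular on the normal scheme $W$.

Now approach the closed point along the initial branch. We can choose $\lambda$ to extend to a coordinate on $\ell_0$, and then the second factor of (5) is a unit. No line splits off the spine over $\pi_1(s)$, so both derivatives in the first factor are regular. By the tangency assumption one of them tends to zero. Thus (5) has a pole, a contradiction. ◇

## E. Three moves.

Let $\tau$ be a type of $V$, with $h\ge1$. In each of the following proofs, a bridge whose parameter $\theta_l$ stays generic keeps its weight and length, by the remarks after D.1.

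**Proposition E.1.** *If $w_1\ge2$, then $V$ has a type with weights $w_1-1,w_2,\dots,w_h$.*

**Proof.** Write $w=w_1$ and $m=m_1$.

Suppose first that $F$ contains points $x_1+as$, and take $a$ maximal. Use the wall on which the ends of the first bridge are
$$-x_1-as\qquad\text{and}\qquad z=x_1+(a+2m)s .$$
The line of $R_1$ through $x_1+as$ splits off the spine. In this orbit, the lines of $R_1$ in the tails pass through points $x_1+is$ with $i<a$. Those in the bridge pass through such points with $i>a$. So D.2(a) holds.

Otherwise $F$ contains no point $-x_1+as$ either, because the sum of $Y$ is $2gs$. Use the wall with ends $s-x_1$ and $z=x_1+(2m-1)s$. Then D.2(b) holds.

In both cases $Y(C_0)$ has multiplicity $w\ge2$ at $z$, which is impossible for a tail. By D.2 there is a branch which is not similar to the initial one. Denote its data by primes. Its first bridge has the same limits of ends, and the net multiplicity at $z$ gives $w'=w$ if $z\notin F'$, and $w'=w-1$ if $z\in F'$. If $w'=w$, the other net multiplicities give $F'=F$ and $n'=n$, and the branch is similar. Hence $w'=w-1$. ◇

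**Proposition E.2.** *If $w_1=1$ and $n\neq0$, then $V$ has a type with the same weights and a longer first bridge.*

**Proof.** Write $m=m_1$. Choose $\epsilon$ and $j$ with $n_{\epsilon,j}>0$ and $j$ maximal. Use the wall with ends
$$\epsilon-js\qquad\text{and}\qquad z=\epsilon+(j+2m)s .$$
The line of $R_1$ through $\epsilon\pm js$ splits off the spine. In this orbit, the lines of $R_1$ in the tails pass through points $\epsilon+is$ with $|i|<j$, and those in the bridge have $|i|>j$. The multiplicity of $Y(C_0)$ at $z$ is one, which is impossible for a tail. So D.2(a) gives a branch which is not similar to the initial one.

The ends of its first bridge tend to $z$ and to one of $\epsilon\pm js$, since their sum is a positive multiple of $2s$. The net multiplicity at $z$ gives $w'+2n'_{\epsilon,j+2m}=1$, so $w'=1$. If the second limit were $\epsilon-js$, the net multiplicities would make the branch similar. So it is $\epsilon+js$, and the length is $m+j$. ◇

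**Proposition E.3.** *Assume that all weights are one and that $n=0$. If $F\ne\emptyset$, or if $m_l\ge2$ for some $l\ge2$, then $V$ has a type with all weights one, the same $m_1$, and $n\ne0$.*

**Proof.** In each case we give a wall to which D.3 applies, and at which every branch with $n=0$ has property (T). The lemma then provides a branch with $n\ne0$.

*Case 1: $m=m_l\ge2$ for some $l\ge2$.* Use the wall on which the $l$-th bridge has ends $s$ and $(2m-1)s$. Let $\ell_0$ be the fibre of $\pi_2$ through $s$. It is irreducible and tangent to $E$.

On any branch, the ends of this bridge tend to $(2m-1)s$ and to one of $\pm s$. The net multiplicity at $(2m-1)s$ shows that the weight is one. If $n=0$, the net multiplicity at $s$ forces the sign $+$. Only the line at that end tends to $\ell_0$, so (T) holds.

Now let $F\ne\emptyset$. Since the sum of $Y$ is $2gs$, for some $i$ the set $F$ contains points $\pm x_i+as$ with both signs. Taking the least $a$ for each sign, we are in one of the next two cases. In both, all $\theta_l$ stay generic.

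*Case 2: $F$ contains $y=\pm x_i+as$ with $a\ge3$, but not $y-2s$.* Use the wall $\pm x_i'=\frac{1-a}{2}s$. It is a closed point of $\operatorname{Spec}A$, because $a\le2g$. Let $\ell_0$ be the fibre of $\pi_2$ through $s$, again irreducible and tangent to $E$.

The only points allowed in (4) which tend to $\pm s$ are $y$, $y-2s$ and $s$. The net multiplicity at $s$ is one. So on a branch with $n=0$, the set $F$ contains $y$ but not $y-2s$. In the tail at $y$, only the last line tends to $\ell_0$. Thus (T) holds.

*Case 3: $F$ contains $s+x_i$ and $s-x_i$.* Use the wall $x_i'=0$, and let $\ell_0=e_i^+$. The divisor $Y(C_0)$ has multiplicity two at $s$, so $\Gamma_0$ is tangent to $E$ there.

The only points allowed in (4) which tend to $\pm s$ are $s\pm x_i$ and $s$. So on a branch with $n=0$, the set $F$ contains both $s\pm x_i$. The tails there are $e_i^+$ and $e_i^-$, and (T) holds with $y=s+x_i$.

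In all three cases no point tends to $-s$ on the initial branch, as D.3 requires. ◇

Let $\tau_0$ be the type with $F=\emptyset$, $n=0$, all weights one, and lengths $(g-h+1,1,\dots,1)$.

**Corollary E.4.** *For $h\ge1$, every irreducible component of $V_h$ over $K$ has the type $\tau_0$.*

**Proof.** By E.1, applied to each bridge, there are types with all weights one. Among these, and among their numberings, choose one with $m_1$ maximal. By E.2 it has $n=0$. If it were not $\tau_0$, then E.3 followed by E.2 would increase $m_1$. ◇

## F. Proof of Theorems 1 and 2.

**Lemma F.1.** *Let $C\in|L|$ be a nodal curve on a fibre of a family of polarised K3 surfaces, or of $\mathcal X\to B$. On a singular fibre, assume that its components are transverse to $E$. Suppose that $C$ has exactly $g-h$ nodes at smooth points of the surface, and that the partial normalisation $C'$ at these nodes is connected.*

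*Then, near $C$, the locus where these nodes persist is smooth over the base, of relative dimension $h$, with relative tangent space $H^0(\omega_{C'})$. On smooth fibres it coincides with $V_h$.*

**Proof.** Étale locally the locus is given by $g-h$ equations, the smoothing parameters of the nodes. The tangent space to $|L|$ is $H^0(\omega_C)$, of dimension $g$. The linearised equations say that a section vanishes at the nodes. They therefore define $H^0(\omega_{C'})$, which has dimension $h$, so they are independent.

At a node on $E$, the family of curves is étale over $\{uv=t\}$, so this node is smoothed when $t\ne0$. This gives the last assertion. ◇

**Proposition F.2.** *For $1\le h\le g$, the Severi variety $V_h$ of $X_K$ is geometrically irreducible, and its general member is nodal.*

**Proof.** Take a curve of type $\tau_0$, over any point of $\operatorname{Spec}A$, whose bridges lie in distinct free orbits. It is reduced and transverse to $E$. Off $E$, its singular points are the $g-h$ nodes where the spine crosses the lines of the first bridge in $R_1$.

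By F.1, the closure $\overline{V_h}$ is smooth over $B$ at this curve. By E.4 every component over $K$ passes through it. So $V_h$ is irreducible over $K$, and its general member is nodal.

Choose constants $\theta_1,\dots,\theta_h\in E(k)$ with $2\theta_l\ne0$ and $\theta_l\ne\pm\theta_{l'}$ for $l\neq l'$. They give distinct free orbits at every point of $\operatorname{Spec}A$. So they define a section over $\operatorname{Spec}A$ of the smooth locus of $\overline{V_h}\to B$. This section lifts to $A[[t]]$, by smoothness and completeness. Hence $V_h$ has a smooth $K$-rational point, and is geometrically irreducible. ◇

**Proof of Theorem 1.** By B.2, C.2 and F.2, the surface $X=X_{\bar K}$ has all the stated properties. Take a component of $\mathcal F_g$ containing its moduli point. Let $X'$ be the geometric generic member of this component, and specialise $X'$ to $X$ over a discrete valuation ring. All members of $|L|$ on $X'$ are integral, because this holds on $X$.

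Let $V'$ be a component of $V_h(X')$. It has dimension at least $h$, by C.1. Its limit has the same dimension, and lies in the union of the $V_{h'}(X)$ with $h'\le h$. Since $\dim V_{h'}(X)\le h'$, we get $\dim V'=h$.

If $h\ge1$, the limit must be the closure of $V_h(X)$. So all components of $V_h(X')$ specialise to the same nodal curve. By F.1 there is only one such component, and its general member is nodal. These properties are constructible, so they hold on a non-empty open subset of $\mathcal F_g$. ◇

**Proof of Theorem 2.** Let $z_1,\dots,z_h\in X$ be general. By the dimension statements of Theorem 1, only finitely many curves $C\in|L|$ of geometric genus at most $h$ pass through them. Each is a general member of $V_h$, on which the $z_i$ are general points. So $C$ is nodal and $H^0(\omega_{\widetilde C}(-\sum z_i))=0$.

By [D], the pair $(X,L)$ lifts to a complete discrete valuation ring of characteristic zero. Lift the points too. By F.1, the scheme of these nodal curves through the points is étale over the ring. Conversely, every curve of genus at most $h$ through the lifted points is integral and specialises to one of them.

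So the number of curves is the same on both fibres. On the generic fibre their normalisations are all the stable maps of genus $h$ through the points, and each is a reduced isolated point of the moduli space. Their number is therefore the reduced Gromov–Witten invariant, which is $N_{g,h}$ by [BL]. ◇

## G. Examples.

**Example 1.** Let $g=2$ and $h=1$. Then $|L|$ is a plane and $V_1$ is a curve. Formula (4) allows the following types:

* a bridge of weight and length one, together with the two tails $e_i^\pm$, giving sixteen lines;
* such a bridge together with a tangent fibre of $\pi_2$, giving one line for each point of $E[2]$;
* a bridge of weight two and length one;
* a bridge of weight one and length two, which is $\tau_0$.

Proposition E.1 leads from the third kind to the first, E.3 from the first to the second, and E.2 from the second to $\tau_0$. The curve $V_1$ has degree $N_{2,1}=30$.

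**Example 2.** Let $X$ be a general quartic surface, in any characteristic, and lie in the open set of Theorem 1. Its plane sections of geometric genus one form an irreducible curve in the dual space. The general one has two nodes, and $N_{3,1}=480$ of them pass through a general point of $X$.
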